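\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\pa}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\ff}{\mathbf f}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\dist}{\mathrm{dist}}

\theoremstyle{plain}
\newtheorem{theorem}{\indent\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\indent\sc Lemma}
\newtheorem{cor}[theorem]{\indent\sc Corollary}
\newtheorem{proposition}[theorem]{\indent\sc Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{\indent\sc Definition}
\newtheorem{fact}[theorem]{\indent\sc Fact}
\newtheorem{remark}[theorem]{\indent\sc Remark}
\numberwithin{equation}{section}

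\title[Schwarz's map for irreducible $F_2$]
{Schwarz's map for Appell's second hypergeometric system
with irreducible monodromy of signature $(2,2)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider Appell's second system $\cF_2$ with rational parameters in an
open region where it is irreducible and has an invariant Hermitian form of
signature $(2,2)$. We prove that the inverse of Schwarz's map is a
single-valued automorphic function on the symmetric domain of $U(2,2)$
if and only if an integrality condition of Picard--Deligne--Mostow type holds.
Besides a classical series with quadric image, this condition has exactly
$124$ solutions up to symmetry. For each of them, Schwarz's map embeds a
contractible surface transcendentally in $\P^3$, and the monodromy group is
discrete, Zariski dense and thin, with an explicit presentation.
The analogous results hold for three systems in three variables.
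\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The ratio of two independent solutions to the hypergeometric equation
$$x(1-x)f''+\big(c-(a+b+1)x\big)f'-abf=0$$
is a multi-valued map to $\P^1$, called Schwarz's map. Suppose that
$|1-c|$, $|c-a-b|$, $|a-b|$ are reciprocals of integers with sum less than $1$.
Then Schwarz's theorem answers three questions at once. The image, completed
over the singular points, is a disc. The monodromy group is a discrete triangle
group. The inverse is a single-valued automorphic function.

In several variables, these questions have been answered for systems with a
special structure. For Appell's $F_1$ and Lauricella's $F_D$, the image is open
in a ball, and the theory is due to Picard, Terada \cite{Te}, and Deligne and
Mostow \cite{DM}. For the systems in \cite{SY} and \cite{MSY} used in
uniformization, the image is open in a quadric. For Appell's second system
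$\cF_2(a,b_1,b_2,c_1,c_2)$, Kato \cite{Ka} determined the finite irreducible
monodromy groups. Matsumoto, Sasaki, Terasoma and Yoshida \cite{MSTY}, and
Matsumoto, Osafune and Terasoma \cite{MOT}, treated reducible cases in which
Schwarz's map becomes an Abel--Jacobi map; its image, monodromy and inverse
are described in \cite{MOT} for
$\cF_2(\frac12,\frac14,\frac14,\frac12,\frac12)$.
A general irreducible $\cF_2$ has none of these structures. It has rank $4$ in
two variables, its image is a transcendental surface in $\P^3$, and there is no
known space of which Schwarz's map could be shown to be a covering.

In this paper, we answer the three questions for irreducible systems $\cF_2$.
We take rational parameters in the region
\begin{equation}\label{eq:region-F2}
0<c_1-1<b_1<1,\qquad 0<c_2-1<b_2<1,\qquad c_1+c_2-2<a<1 .
\end{equation}
The monodromy then preserves a Hermitian form of signature $(2,2)$ on $\C^4$.
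Let $\D$ be the set of positive definite planes $W\subset\C^4$. It is the
$4$-dimensional bounded symmetric domain of type $I_{2,2}$, and its points are
lines in $\P^3$. We compare the image of Schwarz's map with $\D$ by
intersecting it with these lines.

We introduce a condition (INT) on the local exponents in
Definition \ref{def:INT}. Theorem \ref{th:image} states that, under (INT),
Schwarz's map extends to an embedding of a contractible Stein surface $Y$, and
that \emph{every line $W\in\D$ meets the image in exactly one point}.
Hence the inverse of Schwarz's map is single-valued, and the variables $x_1,x_2$
become automorphic functions on $\D$. Theorem \ref{th:converse} states that
(INT) is also necessary for single-valuedness on $\D$.

We solve (INT) in the Appendix. There is one infinite series, in which
$c_1=2b_1$, $c_2=2b_2$, $a=b_1+b_2-\frac12$ and the image lies in a quadric
\cite{SY}. Up to symmetry there are exactly $124$ other solutions, for example
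$$\cF_2\Big(\frac{11}{12},\frac7{12},\frac7{12},\frac76,\frac76\Big),\qquad
\cF_2\Big(\frac56,\frac23,\frac23,\frac43,\frac76\Big).$$

We study the monodromy group $\Gamma$ in Section \ref{sec:monod}. Under (INT)
it is discrete in $PU(2,2)$, and it is the quotient of the fundamental group
of the regular locus by powers of meridians. In the $124$ cases it is Zariski
dense and of infinite covolume, and so it is thin in the sense of \cite{Sa}.
To our knowledge, the thin monodromy groups in the literature come from
families over curves \cite{BT,FMS,Fi}, from non-arithmetic ball quotients
\cite{DM}, or from subgroups of products as in \cite{No}. Here the Zariski
closure is simple of higher rank, and the period map embeds a manifold of
dimension greater than one. In Section \ref{sec:inverse}, we express the
inverse of Schwarz's map through Poincar\'e series in the periods.

The proofs apply to a family of double integrals in any number of variables,
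which contains the integrals for $\cF_2$. We work with this family throughout.
It gives three further examples, in three variables and with monodromy in
$PU(3,3)$.

The completion of the regular locus by stable configurations is taken from
\cite{DM}. The key step, Theorem \ref{th:spacelike}, adapts to complex manifolds
the argument showing that a complete spacelike submanifold of maximal dimension
in a real pseudo-hyperbolic space is a graph; see \cite{Me,CTT}.
The closest earlier result is that of Filip \cite{Fi}. For variations of Hodge
structure of type $(1,1,1,1)$ over curves, he derives discreteness, a Torelli
theorem and a uniformization by incidence from the invertibility of one
Kodaira--Spencer map. Li and Zhang \cite{LZ} use Riemann surfaces in complex
pseudo-hyperbolic spaces to obtain discrete surface groups.
We do not treat parameters outside the region \eqref{eq:region-F2} and its
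generalization \eqref{eq:region}.

\section{Appell's second system and Euler type integrals}

Let $I$ and $J$ be disjoint sets with $m_1\ge2$ and $m_2\ge2$ elements. The
letter $i$ always denotes an element of $I$, and $j$ an element of $J$. We fix
positive rational numbers $\kappa$ and $\mu_k$ $(k\in I\cup J)$, write
$\mu_S=\sum_{k\in S}\mu_k$, and assume throughout that
\begin{equation}\label{eq:region}
p=1-\mu_I>0,\qquad q=1-\mu_J>0,\qquad p+q+\kappa<1 .
\end{equation}
Let $Z\subset\C^{I\cup J}$ be the set of points $z$ with distinct coordinates,
and let $X$ be its quotient by the affine group of $\C$. The dimension of $X$
is $m=m_1+m_2-2$. For $z\in Z$, we set
$$\Psi=(t-s)^{\kappa}\prod_{i\in I}(t-z_i)^{-\mu_i}
\prod_{j\in J}(s-z_j)^{-\mu_j},\qquad
\omega=\frac{\Psi\,dt\wedge ds}{t-s}.$$

\begin{remark}
Let $I=\{1,2\}$, $J=\{3,4\}$ and $z=(0,x_1,1,1-x_2)$. Then $X$ is identified
with the set $x_1x_2(1-x_1)(1-x_2)(1-x_1-x_2)\ne0$. By the substitution
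$t=x_1t_1$, $s=1-x_2t_2$, the form $\omega$ becomes a constant times
$$x_1^px_2^q\cdot t_1^{b_1-1}(1-t_1)^{c_1-b_1-1}t_2^{b_2-1}(1-t_2)^{c_2-b_2-1}
(1-t_1x_1-t_2x_2)^{-a}dt_1\wedge dt_2,$$
where
\begin{equation}\label{eq:abc}
(a,b_1,b_2,c_1,c_2)=(1-\kappa,\ 1-\mu_1,\ 1-\mu_3,\ 1+p,\ 1+q).
\end{equation}
Up to the factor $x_1^px_2^q$, this is the Euler integrand for $\cF_2$
(\cite[\S2]{MOT}). Our assumptions become \eqref{eq:region-F2}.
\end{remark}

Let $U_z\subset\C^2$ be the complement of the lines $t=s$, $t=z_i$, $s=z_j$.
Its Euler number is $m_1m_2$. Add the line at infinity, and blow up the two
multiple points on it. The boundary then has normal crossings, and the pole
orders of $\omega$ along its components are
$$\mu_k,\quad 1-\kappa,\quad p+q+\kappa,\quad p+\kappa,\quad q+\kappa .$$
They all lie in the open interval $(0,1)$. In particular none is an integer,
so the following fact applies. Let $H_z$ be the second twisted de Rham
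cohomology group of $U_z$ associated with $\Psi$.

\begin{fact}[\cite{AK,ESV}]\label{fact:ESV}
The space $H_z$ has dimension $m_1m_2$ and coincides with the corresponding
group with compact supports. It is spanned by the classes of
$\Psi\,d\log\ell\wedge d\log\ell'$, where $\ell,\ell'$ run through the linear
factors in $\Psi$.
\end{fact}

We write $[h]\in H_z$ for the class of $h\Psi\,dt\wedge ds$, and set
$$f=\Big[\frac1{t-s}\Big],\qquad u_{ij}=\Big[\frac1{(t-z_i)(s-z_j)}\Big].$$
By the Gauss--Manin connection, we regard them as multi-valued functions on $Z$
with values in a fixed fiber $V=H_{\dot z}$. The function $f$ is invariant under
translations and homogeneous of degree $\delta=p+q+\kappa-1\ne0$.

\begin{definition}
Schwarz's map $\ff$ is the multi-valued map $X\to\P(V)$ induced by $f$. Its
monodromy group in $PGL(V)$ is denoted by $\Gamma$.
\end{definition}

For $\xi\in\C^{I\cup J}$ and a matrix $u=(u_{ij})$, we put
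$$\lambda_\xi(u)=\sum_{i,j}\mu_i\mu_j(\xi_j-\xi_i)u_{ij},
\qquad \theta_{kl}=d\log(z_k-z_l).$$

\begin{proposition}\label{prop:Pfaff}
The classes $u_{ij}$ form a basis of $H_z$ for every $z\in Z$. They satisfy
\begin{equation}\label{eq:df}
\kappa\,\pa_\xi f=\lambda_\xi(u),\qquad \kappa\delta f=\lambda_z(u),
\end{equation}
\begin{equation}\label{eq:Pfaff}
\begin{split}
du_{ij}={}&\sum_{k\in I-\{i\}}\mu_k(u_{kj}-u_{ij})\theta_{ik}
+\sum_{l\in J-\{j\}}\mu_l(u_{il}-u_{ij})\theta_{jl}\\
&+\Big(\kappa u_{ij}-\sum_{k\in I}\mu_ku_{kj}-\sum_{l\in J}\mu_lu_{il}\Big)
\theta_{ij}.
\end{split}
\end{equation}
The map $\ff$ is an immersion, and the values of any germ of $f$ span $V$.
\end{proposition}

\begin{proof}
Integration by parts in $t$ and in $s$ gives
\begin{equation}\label{eq:parts}
\kappa\Big[\frac1{(t-s)(s-z_j)}\Big]=\sum_{k\in I}\mu_ku_{kj},\qquad
\kappa\Big[\frac1{(t-s)(t-z_i)}\Big]=-\sum_{l\in J}\mu_lu_{il}.
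\end{equation}
By Fact \ref{fact:ESV}, the $u_{ij}$ span $H_z$, and hence form a basis.
Differentiation of $\Psi$ and \eqref{eq:parts} give the first formula in
\eqref{eq:df}, and Euler's identity gives the second. The linear form
$\lambda_\xi$ is zero only if all coordinates of $\xi$ are equal. Thus $\ff$ is
an immersion.

By partial fractions,
$\pa u_{ij}/\pa z_k=\mu_k(u_{kj}-u_{ij})/(z_k-z_i)$ for $k\in I-\{i\}$, and
similarly for $l\in J-\{j\}$. Put $h_{ij}=[1/((t-s)(t-z_i)(s-z_j))]$.
Integration by parts gives
$$\sum_{k\in I}\frac{\pa u_{ij}}{\pa z_k}
=-\sum_{l\in J}\frac{\pa u_{ij}}{\pa z_l}=\kappa h_{ij}.$$
The identity $z_i-z_j=(t-s)-(t-z_i)+(s-z_j)$ and \eqref{eq:parts} yield
$$\kappa(z_i-z_j)h_{ij}
=\kappa u_{ij}-\sum_{k\in I}\mu_ku_{kj}-\sum_{l\in J}\mu_lu_{il},$$
which proves \eqref{eq:Pfaff}. Since
$\pa^2f/\pa z_i\pa z_j=\mu_i\mu_jh_{ij}$, the last equality also expresses
$u_{ij}$ by derivatives of $f$. Hence the values of $f$ span $V$.
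\end{proof}

\section{The invariant Hermitian form}

The space $H_z$ is an eigenspace, for a non-trivial character, in the second
cohomology group of a cyclic covering of the blown-up plane. We use two standard
facts from Hodge theory.

\begin{fact}[\cite{De,Gr}]\label{fact:Hodge}
The form $\la\alpha,\beta\ra=\int\alpha\wedge\overline\beta$ on $H_z$ is flat.
There is an orthogonal decomposition $H_z=H^{2,0}\oplus H^{1,1}\oplus H^{0,2}$,
and the form is positive definite on $H^{2,0}$ and $H^{0,2}$ and negative
definite on $H^{1,1}$. The space $H^{2,0}$ consists of the square integrable
holomorphic $2$-forms with the monodromy of $\Psi$, and $H^{0,2}$ consists of
the conjugates of those with the monodromy of $\Psi^{-1}$. The bundles
$F^2=H^{2,0}$ and $F^1=H^{2,0}\oplus H^{1,1}$ are holomorphic, and the
derivatives of sections of $F^2$ lie in $F^1$.
\end{fact}

\begin{fact}[{\cite[\S9]{GS}, \cite[\S9]{Gr}}]\label{fact:extend}
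A polarized variation of Hodge structure with trivial monodromy, defined outside
a proper analytic subset of a complex manifold, extends to a polarized
variation of Hodge structure on the whole manifold.
\end{fact}

Let $\P_+\subset\P(V)$ be the set of positive lines. For a holomorphic map
$\ff$ from a complex manifold to $\P_+$, with a local lift $f$, we define
$$g(\xi)=-\pa_\xi\overline\pa_\xi\log\la f,f\ra
=-\frac{\la(\pa_\xi f)^\perp,(\pa_\xi f)^\perp\ra}{\la f,f\ra},$$
where $\perp$ denotes the component orthogonal to $f$. We call $\ff$
\emph{spacelike} if $g$ is positive definite.

\begin{proposition}\label{prop:signature}
We have $F^2=\C f$ and $\dim H^{1,1}=m$. The form on $V$ has signature $(r,m)$,
where $r=1+(m_1-1)(m_2-1)$, and Schwarz's map is spacelike.
\end{proposition}

\begin{proof}
The form $\omega$ is square integrable, so $f\in F^2$. Consider the forms
$$t^\alpha s^\beta(t-s)^{-\kappa}\prod_i(t-z_i)^{\mu_i-1}
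\prod_j(s-z_j)^{\mu_j-1}dt\wedge ds$$
for $0\le\alpha\le m_1-2$ and $0\le\beta\le m_2-2$. The coefficient has degree
at most $-1-p-\kappa$ in $t$, degree at most $-1-q-\kappa$ in $s$, and total
degree at most $-2-p-q-\kappa$. Hence these forms are square integrable, and
$\dim H^{0,2}\ge r-1$. Therefore $\dim F^1\le m+1$. Since $\ff$ is an immersion,
equality holds. Finally, an element of $F^2$ is $\omega$ times a meromorphic
function on the blown-up plane. This function has no poles, since all pole
orders of $\omega$ are positive. Thus $F^2=\C f$, and $(\pa_\xi f)^\perp$ is a
non-zero element of $H^{1,1}$ for every non-zero tangent vector $\xi$ of $X$.
\end{proof}

\section{Complete spacelike maps}

In this section, $V$ may be any Hermitian space of signature $(r,m)$. Let $\D$
be the set of positive definite subspaces $W\subset V$ of dimension $r$. It is
a bounded symmetric domain of dimension $rm$. Its tangent space at $W$ is
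$\mathrm{Hom}(W,W^\perp)$, and the Hilbert--Schmidt norm $\|\alpha\|$ defines a
complete invariant metric. Every positive definite subspace of $V$ is contained
in some $W\in\D$.

Let $Y$ be a connected complex manifold of dimension $m$, and let
$\ff:Y\to\P_+$ be holomorphic. We set
$$\cI=\{(y,W)\in Y\times\D\mid \ff(y)\subset W\},\qquad
\pr:\cI\ni(y,W)\mapsto W\in\D .$$

\begin{lemma}\label{lem:incidence}
The set $\cI$ is a connected closed submanifold of dimension $\dim\D$, and it is
a fiber bundle over $Y$ with contractible fibers. A pair $(\xi,\alpha)$ is
tangent to $\cI$ at $(y,W)$ if and only if $\pa_\xi f\equiv\alpha(f)\bmod W$.
In this case $g(\xi)\le\|\alpha\|^2$.
\end{lemma}

\begin{proof}
The set $\cI$ is the pull-back of a homogeneous bundle over $\P_+$. The fiber
over $y$ is the domain attached to $\ff(y)^\perp$, which has dimension $(r-1)m$.
The tangency condition is the derivative of the relation $f\in W$. Choose the
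lift so that $\la f,f\ra=1$ and $\pa_\xi f\perp f$ at $y$, and write
$\pa_\xi f=w+\alpha(f)$ with $w\in W$. Then
$$g(\xi)=-\la w,w\ra-\la\alpha(f),\alpha(f)\ra\le\|\alpha\|^2.\qedhere$$
\end{proof}

\begin{theorem}\label{th:spacelike}
Suppose that $\ff$ is spacelike and that $g$ is complete. Then for every
$W\in\D$ there is exactly one point $\varpi(W)\in Y$ whose image lies in $W$.
The map $\varpi:\D\to Y$ is holomorphic and surjective, and it does not increase
distances. The manifold $Y$ is contractible, and $\ff$ is a closed embedding of
$Y$ in $\P_+$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:incidence}, the pull-back by $\pr$ of the metric of $\D$ is at
least half of the metric induced from $Y\times\D$. The latter is complete, since
$\cI$ is closed. Thus $\pr$ is a local isometry from a complete connected
manifold, and so it is a covering. Since $\D$ is simply connected, $\pr$ is
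biholomorphic. We define $\varpi$ as the first component of $\pr^{-1}$. The
assertions on $\varpi$ and the contractibility of $Y$ follow from
Lemma \ref{lem:incidence}.

Every positive line lies in some $W$, so the immersion $\ff$ is injective. For a
compact set in $\P_+$, these $W$ can be chosen in a compact subset of $\D$.
Hence $\ff$ is proper.
\end{proof}

\begin{cor}\label{cor:cosh}
Under the same assumptions, unit vectors $f\in\ff(y)$ and $f'\in\ff(y')$ satisfy
$$|\la f,f'\ra|\ge\cosh\dist(y,y').$$
The manifold $Y$ is Stein.
\end{cor}

\begin{proof}
Fix $y'$ and put $\f(y)=|\la f,f'\ra|$. If $\f(y)<1$, then $f$ and $f'$ span a
positive definite plane, contrary to Theorem \ref{th:spacelike}. Thus $\f\ge1$,
and $\log\f^2$ is a real analytic potential of $g$. In particular, $\f>1$ on a
dense set. At a point of this set, $f$ and $f'$ span a plane of signature
$(1,1)$. Let $W_0$ be a maximal positive definite subspace of its orthogonal
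complement. The points $\C f\oplus W_0$ and $\C f'\oplus W_0$ of $\D$ are joined
by a path of length $\cosh^{-1}\f(y)$, and $\varpi$ maps them to $y$ and $y'$.
This proves the inequality on a dense set, and hence everywhere. It shows that
$\log\f^2$ is a strictly plurisubharmonic exhaustion.
\end{proof}

\section{Schwarz's map near the singular locus}

\subsection{Local exponents}
We add an index $0$, and set
$$K=\{0\}\cup I\cup J,\qquad z_0=\infty,\qquad \mu_0=p+q+2\kappa .$$
Then $\mu_K=2(1+\kappa)$, and each $\mu_k$ is less than $1+\kappa$. A point of
$(\P^1)^K$ is \emph{stable} if $\mu_S<1+\kappa$ for every set $S$ of indices with
a common coordinate. Let $X_{st}\supset X$ be the quotient of the set of stable
points by $PGL_2(\C)$. By \cite[\S4]{DM}, it is smooth, and it becomes a normal
projective variety after finitely many points are added. These points, the
\emph{cusps}, correspond to the partitions of $K$ into two sets of weight
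$1+\kappa$.

For distinct $k,l\in K$, we define
$$e_{kl}=\begin{cases}
1-\mu_k-\mu_l&\text{if $k,l\in I$ or $k,l\in J$},\\
1+\kappa-\mu_k-\mu_l&\text{otherwise.}
\end{cases}$$
The complement $X_{st}-X$ is the union of the divisors $D_{kl}=\{z_k=z_l\}$ with
$e_{kl}>0$. Note that
\begin{equation}\label{eq:e0}
e_{0i}=\mu_I-\mu_i-\kappa-q,\qquad e_{0j}=\mu_J-\mu_j-\kappa-p .
\end{equation}

Near a point of $X_{st}$, we normalize $f$ as follows. We choose two coordinates
which are finite and distinct at this point, and fix them to be $0$ and $1$. We
then multiply $f$ by $z_k^{\mu_k}$ for each $k\ne0$ with $z_k=\infty$ at this
point. This twists the monodromy by a character of finite order.

\begin{lemma}\label{lem:local}
Suppose that $e=e_{kl}$ is positive and different from $1$. Take a point of
$D_{kl}$ at which no other coordinates coincide, and local coordinates
$(y_1,\dots,y_{m-1},\e)$, where $\e=z_k-z_l$, or $\e=1/z_l$ if $k=0$. Then
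$$f=A_0(y,\e)+\e^{e}A_1(y,\e)+\e^{e'}A_2(y,\e)$$
with holomorphic $A_0,A_1,A_2$. The last term occurs only for $D_{0i}$, with
$e'=e+q$, and for $D_{0j}$, with $e'=e+p$. The terms which occur are not
identically zero, and lie in distinct eigenspaces of the local monodromy. The
vectors
$$A_0,\quad \pa A_0/\pa y_1,\ \dots,\ \pa A_0/\pa y_{m-1},\quad A_1$$
are linearly independent at $\e=0$.
\end{lemma}

\begin{proof}
We work on $Z$ before fixing two coordinates. The system \eqref{eq:Pfaff} has a
logarithmic pole along $\e=0$ with a constant residue $R$. We shall see that $R$
is diagonalizable and that its distinct eigenvalues $\alpha$ are distinct modulo
$\Z$. Hence $u=\sum_\alpha\e^\alpha u^\alpha$, where $u^\alpha$ is holomorphic
and has entries in an eigenspace of the local monodromy. Since $u$ is a
fundamental solution, a linear form $\lambda$ on $\C^{I\times J}$ satisfies
$\lambda(u^\alpha)=0$ at a point of $\e=0$ if and only if it vanishes on
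$\ker(R-\alpha)$.

Suppose that $k,l\ne0$. If $(k,l)=(i,j)$, the image of $R$ is the
$(i,j)$-th coordinate axis. If $k,l\in I$, it consists of the matrices supported
on rows $k,l$ with $\mu_ku_{kj}+\mu_lu_{lj}=0$ for all $j$. The case $k,l\in J$
is symmetric. In each case $R$ acts on its image by $e-1$, and
\begin{equation}\label{eq:tangent}
\lambda_\xi\text{ vanishes on the image of }R\iff\xi_k=\xi_l .
\end{equation}
The second formula in \eqref{eq:df} now gives $f=A_0+\e^eA_1$. The first, for
$\xi_k\ne\xi_l$, gives $A_1\ne0$ at $\e=0$. If $\xi_k=\xi_l$ and $\xi$ is not a
translation, then $\lambda_\xi$ is non-zero on $\ker R$, and so
$\pa_\xi A_0\ne0$ at $\e=0$. The Euler vector field sends $A_0$ to $\delta A_0$,
and the independence follows.

For $D_{0i}$, the residue is given by
$$(Ru)_{kj}=\mu_i(u_{kj}-u_{ij})\quad(k\ne i),\qquad
(Ru)_{ij}=(\mu_I-\kappa)u_{ij}+\sum_{l\in J}\mu_lu_{il}.$$
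By \eqref{eq:e0}, its eigenvalues are $\mu_i$, $\mu_i+e+q$ and $\mu_i+e+1$, where
$0<e<e+q<1$. The first eigenspace consists of the matrices whose $i$-th row is
zero. The polar part of $\lambda_z$ is $-\e^{-1}\mu_i\sum_l\mu_lu_{il}$. It
vanishes on the first two eigenspaces, but not on the third. Thus \eqref{eq:df}
gives the stated form of $\e^{-\mu_i}f$, with $A_1\ne0$ at $\e=0$. If $\xi_i=0$
and the other coordinates of $\xi$ are not all equal, then $\lambda_\xi$ is
non-zero on the first eigenspace, and so $\pa_\xi A_0\ne0$ at $\e=0$. Since
$A_0|_{\e=0}$ is homogeneous of degree $\delta+\mu_i=-e$, the independence
follows as before. The case $D_{0j}$ is symmetric.

No term vanishes identically, because the values of $f$ span $V$.
\end{proof}

\subsection{The integrality condition}

\begin{definition}\label{def:INT}
We say that (INT) holds if the following conditions are satisfied.
\begin{enumerate}
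\item If $e_{kl}>0$, then $n_{kl}=1/e_{kl}$ is an integer $\ge2$.
\item If $e_{0i}>0$, then $q\,n_{0i}\in\Z$. If $e_{0j}>0$, then
$p\,n_{0j}\in\Z$.
\end{enumerate}
\end{definition}

For $\kappa=0$, condition (1) is that of Picard and Deligne--Mostow. In the rest
of this section we assume (INT). In particular, for all indices,
\begin{equation}\label{eq:bounds}
e_{kl}\le\tfrac12,\qquad e_{0i}\le q,\qquad e_{0j}\le p .
\end{equation}

\begin{lemma}\label{lem:cluster}
Let $S\subset K$ satisfy $\mu_S\le1+\kappa$.
\begin{enumerate}
\item One of the sets $I,J$ contains all but at most one element of $S$.
\item If $\mu_S<1+\kappa$, then $|S|\le3$. If moreover $|S|=3$, then the sum of
the three numbers $e_{kl}$ $(k,l\in S)$ exceeds $1$.
\end{enumerate}
Consequently, all $e_{ij}$ are positive, and one of the two sets defining a cusp
is of the form $J\cup\{i\}$ or $I\cup\{j\}$.
\end{lemma}

\begin{proof}
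Suppose that $S\supset\{0,i,j\}$. Then $e_{0i}+e_{0j}+e_{ij}\ge1+\kappa$, and
\eqref{eq:bounds} gives $p+q>\frac12$. This contradicts
$p+q<\mu_0\le e_{ij}\le\frac12$. If $S$ contains two elements $i,i'$ of $I$ and
two elements $j,j'$ of $J$, then $e_{ij}+e_{i'j'}\ge1+\kappa$, contrary to
\eqref{eq:bounds}. This proves (1).

Let $\mu_S<1+\kappa$. By (1), four elements $k,l,k',l'$ of $S$ would satisfy
$e_{kl}+e_{k'l'}>1$, which is impossible. If $|S|=3$, the sum in question is
$3-2\mu_S$ when $S\subset I$ or $S\subset J$, and $3+2\kappa-2\mu_S$ otherwise.
It exceeds $1$ in both cases.

If $e_{ij}\le0$, then $K-\{i,j\}$ violates (1). For a cusp, the set containing
$0$ misses $I$ or $J$ by (1). The other set then contains $I$ or $J$, and by (1)
it has exactly one further element.
\end{proof}

\begin{fact}[\cite{ST}]\label{fact:Klein}
Let $n_1,n_2,n_3\ge2$ be integers with $1/n_1+1/n_2+1/n_3>1$. There is a finite
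reflection group $G\subset U(2)$ whose quotient map $\C^2\to\C^2/G\simeq\C^2$ is
branched exactly over three lines through the origin, with indices
$n_1,n_2,n_3$.
\end{fact}

Let $X'\to X$ be the Galois covering with group $\Gamma$ on which $\ff$ is
single-valued.

\begin{proposition}\label{prop:Y}
The covering $X'\to X$ extends to a branched covering $Y\to X_{st}=Y/\Gamma$ with
finite stabilizers and with index $n_{kl}$ over $D_{kl}$. The space $Y$ is a
manifold, and $\ff$ extends to a spacelike map $Y\to\P_+$.
\end{proposition}

\begin{proof}
Fix a point of $X_{st}$. By Lemma \ref{lem:cluster}, at most three coordinates
coincide at any point of $\P^1$. To each pair of coinciding coordinates attach
the cyclic covering of $\C$ of degree $n_{kl}$, and to each triple attach the
covering of $\C^2$ in Fact \ref{fact:Klein}. Their product presents a
neighborhood of the point as $B/G$, where $B$ is a ball, $G$ is finite, and
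$B\to B/G$ is branched exactly over the $D_{kl}$ with indices $n_{kl}$.

At a general point of $B$ over $D_{kl}$, we have $\e=w^{n_{kl}}$ for a coordinate
$w$. By Lemma \ref{lem:local} and (INT),
$$f=A_0(y,w^{n_{kl}})+wA_1(y,w^{n_{kl}})+w^\nu A_2(y,w^{n_{kl}}),$$
where $\nu\ge2$ is an integer if the last term occurs. Thus $f$ is single-valued
near this point, and $\ff$ is an immersion there. Since $B$ is simply connected,
the monodromy is trivial on the part of $B$ over $X$. By Fact \ref{fact:extend},
the variation of Hodge structure extends to $B$. In particular, we obtain
$\ff:B\to\P_+$. Its differential
$$TB\longrightarrow\mathrm{Hom}(F^2,F^1/F^2)$$
is a holomorphic map between bundles of rank $m$. It is invertible outside a set
of codimension $2$, so its determinant has no zeros. Hence $\ff$ is spacelike on
$B$.

After shrinking $B$, the map $\ff$ is injective on $B$. It is equivariant for
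the local monodromy $G\to\Gamma$, which is therefore injective. Thus each
component of $X'$ over $B/G$ is a copy of the part of $B$ over $X$. We obtain $Y$
by replacing these components with copies of $B$; the charts are compatible
since each is the normalization of the covering.
\end{proof}

\subsection{Completeness}

\begin{proposition}\label{prop:complete}
The metric $g$ on $Y$ is complete.
\end{proposition}

\begin{proof}
It suffices to show that each cusp is at infinite distance in $X_{st}$. Paths can
be approximated by paths in $X$, so we work in $X$. By Lemma \ref{lem:cluster}
and symmetry, we may assume that the cusp is given by $\mu_i+\mu_J=1+\kappa$. Put
$I'=I-\{i\}$, and normalize $z$ by $z_i=0$ and $\min_{k\in I'}|z_k|=1$. The cusp
is approached exactly when $\e=\max_j|z_j|$ tends to $0$. Put $L=\log(1/\e)$. We
rescale $\omega$ by replacing $t-z_k$ with $1-t/z_k$ for $k\in I'$. The letter
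$C$ denotes positive constants independent of $z$.

We first show that
\begin{equation}\label{eq:norm}
\la f,f\ra\le CL .
\end{equation}
By H\"older's inequality with exponents $\mu_J/\mu_j$,
$$\int_\C|t-s|^{2\kappa-2}\prod_j|s-z_j|^{-2\mu_j}\,d^2s
\le C\prod_j|t-z_j|^{-2\mu'_j},\qquad \mu'_j=\mu_j\Big(1-\frac\kappa{\mu_J}\Big).$$
Here $\mu'_j>0$ and $\mu_i+\sum_j\mu'_j=1$. In the remaining integral over $t$,
the region $2\e\le|t|\le\frac12$ contributes at most $CL$. On the two other
regions we substitute $t=\e\tau$ and $t=1/\tau$, respectively. Each contribution
is then at most
$$C\int_{|\tau|\le2}\prod_h|\tau-\tau_h|^{-2\nu_h}\,d^2\tau,$$
where the $\nu_h$ are fixed positive numbers with sum $1$, one $\tau_h$ is $0$,
and $\max|\tau_h|=1$. Every $\tau$ is at distance at least $\frac12$ from some
$\tau_h$. After this factor is removed, the sum of the $\nu_h$ is less than $1$,
and H\"older's inequality bounds the integral uniformly. This proves
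\eqref{eq:norm}.

Fix a Pochhammer loop $P$ around $0$ and $1$, and consider the tori
$$\gamma_\rho=\{(t,s)=(t,\tau t)\mid |t|=\rho,\ \tau\in P\},\qquad
C\e\le\rho\le1/C .$$
On $\gamma_\rho$ we have
$$\omega=(1-\tau)^{\kappa-1}\tau^{q-1}\prod_{j\in J}\Big(1-\frac{z_j}s\Big)^{-\mu_j}
\prod_{k\in I'}\Big(1-\frac t{z_k}\Big)^{-\mu_k}\frac{dt}t\wedge d\tau .$$
Thus the $\gamma_\rho$ are homologous twisted cycles. Define $v\in H_z$ by
$\la\,\cdot\,,v\ra=\int_{\gamma_\rho}$. It is locally flat, and it is determined
up to a constant of absolute value $1$. Since the tori are mutually disjoint,
$\la v,v\ra=0$. Taking $\rho=\sqrt\e$, we see that $|\la f,v\ra|$ tends to
$8\pi\sin(\pi\kappa)\sin(\pi q)B(\kappa,q)>0$, where $B$ is the beta function.
By \eqref{eq:norm}, the function
$$\f=|\la f,v\ra|/\la f,f\ra^{1/2}=\|v^{2,0}\|$$
satisfies $\f^2\ge1/(CL)$. Here $v^{2,0},v^{1,1},v^{0,2}$ are the Hodge components
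of $v$, and $\|w\|^2=|\la w,w\ra|$.

Let $N$ be a small fixed neighborhood of $\gamma_1$. For a holomorphic $2$-form
$\eta$ with the monodromy of $\Psi^{\pm1}$, the mean value inequality gives
$$\Big|\int_{\gamma_\rho}\eta\Big|^2\le C\int_{\rho N}\eta\wedge\overline\eta .$$
The constant is independent of $\rho$, as one sees by pulling back under the
dilation. We can choose at least $L/C$ radii for which the sets $\rho N$ are
disjoint. By Fact \ref{fact:Hodge}, it follows that $\|v^{2,0}\|^2$ and
$\|v^{0,2}\|^2$ are at most $C/L$. Since $v$ is isotropic,
$$\|v^{1,1}\|^2=\|v^{2,0}\|^2+\|v^{0,2}\|^2\le C\f^2 .$$
Along a path of unit speed, choose a lift $f$ of norm $1$ with $\dot f\perp f$.
Then $\dot f$ is a unit vector in $H^{1,1}$, and so
$|\dot\f|\le\|v^{1,1}\|\le C\f$. Thus $\log\f$ is a Lipschitz function near the
cusp. It tends to $-\infty$, because $\f^2\le C/L$.
\end{proof}

\section{The image of Schwarz's map}

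We consider the following property, which says that the inverse of Schwarz's map
is single-valued on $\D$.
\begin{itemize}
\item[(S)] For every $W\in\D$, there is at most one $x\in X$ such that some
branch of $\ff(x)$ lies in $W$.
\end{itemize}

\begin{theorem}\label{th:image}
Suppose that {\rm(INT)} holds. Then $Y$ is a contractible Stein manifold, and
Schwarz's map is a closed embedding $\ff:Y\to\P_+$. For every $W\in\D$, the
subspace $\P(W)$ meets the image in exactly one point $\ff(\varpi(W))$, and
$\varpi:\D\to Y$ is a surjective $\Gamma$-equivariant holomorphic map. In
particular, the inverse of Schwarz's map is single-valued, and {\rm(S)} holds.
\end{theorem}

\begin{proof}
By Propositions \ref{prop:signature}, \ref{prop:Y} and \ref{prop:complete}, we
can apply Theorem \ref{th:spacelike} and Corollary \ref{cor:cosh}. The
equivariance follows from the uniqueness of the intersection point.
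\end{proof}

\begin{theorem}\label{th:converse}
The property {\rm(S)} holds only if {\rm(INT)} holds.
\end{theorem}

\begin{proof}
Assume (S), and let $e=e_{kl}>0$. Suppose first that $e\ne1$. Let $M\ge2$ be the
least common denominator of the exponents in Lemma \ref{lem:local}, and put
$\e=w^M$. Then $f$ is holomorphic on a polydisc $B$ with coordinates $(y,w)$, and
the variation of Hodge structure extends to $B$ by Fact \ref{fact:extend}. The
restrictions of $\ff$ to $w\ne0$ and to $w=0$ are immersions, and hence
spacelike. Thus no curve in $B$ is mapped into a subspace $\P(W)$. In other
words, the map $\pr:\cI\to\D$ formed for $B$ has discrete fibers. It is
therefore locally a finite branched covering.

By (S), two points of a fiber with $w\ne0$ are of the form $(y,w,W)$ and
$(y,\zeta w,W)$ with $\zeta^M=1$. If $\zeta\ne1$, the minimality of $M$ shows that
$\ff(y,\zeta w)$ and $\ff(y,w)$ are not identically equal. The condition
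$\ff(y,\zeta w)\subset W$ then defines a proper analytic subset of $\cI$. Hence
the local degree of $\pr$ is $1$, and $\pr$ is locally biholomorphic. If
$d\ff(\xi)=0$, then $(\xi,0)$ is tangent to $\cI$, and so $\xi=0$. Thus $\ff$ is
an immersion at $w=0$. Since $M\ge2$ and $e'>e$, this forces $Me=1$. Together
with $Me'\in\Z$, this is (INT) for the pair $k,l$.

It remains to exclude $e=1$, which can occur only for a pair $(i,j)$. In this
case the residue $R$ has rank $1$ and $R^2=0$. The local monodromy is a unitary
transvection $T(v)=v+c\la v,v_0\ra v_0$, and by \eqref{eq:df} and
\eqref{eq:tangent},
$$f=A_0+\frac{\log\e}{2\pi\sqrt{-1}}\,\beta v_0,\qquad \beta=c\la f,v_0\ra .$$
Here $A_0$ and $\beta$ are holomorphic, and $\beta$ vanishes on $\e=0$ but not
identically. For the values $f,\beta$ and $f',\beta'$ at two distinct points, we
have
$$\la T^nf',f\ra=\la f',f\ra+n\,\beta'\overline\beta/\overline c\qquad(n\in\Z).$$
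Let both points tend to a point of $D_{ij}$, with $\arg\e$ bounded, in such a way
that $\beta'\overline\beta/\overline c$ is real and non-zero. Then $f$ and $f'$
tend to a common limit, which is a positive vector by Fatou's lemma. We can
choose $n$ so that $\la T^nf',f\ra$ tends to $0$. Then $f$ and $T^nf'$ eventually
span a positive definite plane, contrary to (S).
\end{proof}

\section{The monodromy of Schwarz's map}\label{sec:monod}

We assume (INT) in this section and the next. Let $\rho_{kl}\in\pi_1(X)$ be a
meridian of $D_{kl}$.

\begin{theorem}\label{th:monod}
The monodromy representation induces an isomorphism
$$\pi_1(X)\big/\la\!\la\,\rho_{kl}^{\,n_{kl}}\mid e_{kl}>0\,\ra\!\ra\simeq\Gamma .$$
The group $\Gamma$ is a discrete subgroup of $PU(r,m)$ of infinite covolume.
\end{theorem}

\begin{proof}
The kernel of the representation is $\pi_1(X')$. Since $Y$ is simply connected,
this group is generated by meridians of $Y-X'$, which are the conjugates of the
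$\rho_{kl}^{n_{kl}}$.

The action of $\Gamma$ on $Y$ is properly discontinuous, and $\varpi$ is
equivariant. Hence the action on $\D$ is properly discontinuous, and $\Gamma$ is
discrete. Take $y\in X'$ and a ball $B$ of radius $\e$ around it whose
translates are disjoint. The set $\varpi^{-1}(B)$ injects into
$\Gamma\backslash\D$ and contains the $\e$-neighborhood of $\varpi^{-1}(y)$. This
fiber is closed and non-compact, since $r\ge2$. Thus $\varpi^{-1}(B)$ contains
infinitely many disjoint balls of radius $\e$.
\end{proof}

We call the parameters \emph{of quadric type} if $m=2$ and all $n_{ij}$ are equal
to $2$. By \eqref{eq:abc}, this means $c_1=2b_1$, $c_2=2b_2$ and
$a=b_1+b_2-\frac12$.

Fix two coordinates to be $0$ and $1$, so that the monodromy acts linearly on $V$.
It also acts on the twisted cohomology with coefficients in $\Z[\zeta]$, where
$\zeta$ is a root of unity generating the monodromy of $\Psi$. Modulo torsion,
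this action gives a subgroup $\Gamma_\Z$ of some $GL_N(\Z)$. The monodromy is
called \emph{thin} if $\Gamma_\Z$ has infinite index in the group of integral
points of its Zariski closure $\mathbf G$.

\begin{fact}[{\cite[\S4]{De}}]\label{fact:Deligne}
The identity component of $\mathbf G$ is semisimple. On any finite covering of
$X$, the Hodge components of a flat tensor are flat.
\end{fact}

\begin{fact}[{\cite[Theorem 1.5]{Kz}}]\label{fact:Katz}
Let $\mathfrak g\subset\mathfrak{sl}(V)$ be an irreducible semisimple Lie algebra
normalized by a pseudo-reflection $T$. If $\det T\ne\pm1$, then
$\mathfrak g=\mathfrak{sl}(V)$. If $\det T=-1$, then $\mathfrak g$ is
$\mathfrak{sl}(V)$ or $\mathfrak{so}(V)$.
\end{fact}

\begin{theorem}\label{th:thin}
Suppose that the parameters are not of quadric type. Then $\Gamma$ is Zariski
dense in $PGL(V)$, the image of Schwarz's map lies in no algebraic hypersurface,
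and the monodromy is thin.
\end{theorem}

\begin{proof}
Let $\mathfrak g$ be the Lie algebra of the Zariski closure of the monodromy in
$GL(V)$. It is semisimple by Fact \ref{fact:Deligne}. An endomorphism commuting
with $\mathfrak g$ is flat on a finite covering, and so are its Hodge components.
A component of type $(n,-n)$ with $n>0$ kills $f$, and hence is zero by
Proposition \ref{prop:Pfaff}. By taking adjoints, the components with $n<0$ are
zero as well. The component of type $(0,0)$ multiplies $f$ by one of its
eigenvalues, and hence is a scalar. Thus $\mathfrak g$ is irreducible.

The monodromy around $D_{ij}$ is, up to a scalar, a pseudo-reflection whose
determinant has order $n_{ij}$. If some $n_{ij}$ exceeds $2$, then
$\mathfrak g=\mathfrak{sl}(V)$ by Fact \ref{fact:Katz}. If
$\mathfrak g=\mathfrak{so}(V)$, the invariant quadratic form is unique up to a
scalar, and so it has pure Hodge type. This forces $\dim H^{0,2}=\dim H^{2,0}$,
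that is, $m=2$. Hence $\mathfrak g=\mathfrak{sl}(V)$ outside the quadric type.
The Zariski closure of the image is invariant under $\Gamma$, so it is $\P(V)$.

It follows that the identity component of $\mathbf G(\R)$ maps onto $PU(r,m)$. If
$\Gamma_\Z$ had finite index in $\mathbf G(\Z)$, it would be a lattice in
$\mathbf G(\R)$ by the theorem of Borel and Harish-Chandra. Pushing forward the
finite invariant measure, we would find that the discrete group $\Gamma$ has
finite covolume. This contradicts Theorem \ref{th:monod}.
\end{proof}

\section{The inverse of Schwarz's map}\label{sec:inverse}

By Theorem \ref{th:image}, a rational function on $X$ pulls back under $\varpi$ to
a $\Gamma$-invariant meromorphic function on $\D$. We now express it in terms of
the period vector $f$. Lift each $\gamma\in\Gamma$ to $SU(V)$. For a unit vector
$v$ in the cone over $\ff(X')$ and a multiple $N$ of $m_1m_2$, we define
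$$\Theta_N(f;v)=\sum_{\gamma\in\Gamma}\frac1{\la f,\gamma v\ra^N}.$$
The terms do not depend on the lifts.

\begin{theorem}\label{th:inverse}
For all sufficiently large $N$, the series $\Theta_N(f;v)$ converge locally
uniformly on the cone over $\ff(Y)$ to $\Gamma$-invariant holomorphic functions.
The ratios $\Theta_N(f;v)/\Theta_N(f;v')$ with non-zero denominator are rational
functions on $X$, and they generate $\C(X)$. In particular, for $\cF_2$ the
components $x_1,x_2$ of the inverse of Schwarz's map are rational expressions in
finitely many of these ratios.
\end{theorem}

\begin{proof}
The indefinite K\"ahler metric of $\P_+$ which induces $g$ has constant
holomorphic curvature, and it is negative definite on the normal bundle of
$\ff(Y)$. By Gauss's equation, the bisectional curvature of $g$ is at least that
of the ambient space. Hence the Ricci curvature of $g$ is bounded below, and the
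volume of balls grows at most exponentially. So does the number of points of an
orbit in a ball. The convergence for large $N$ follows from
Corollary \ref{cor:cosh}.

A ratio is a meromorphic function on $Y/\Gamma=X_{st}$. Since $m\ge2$, it extends
meromorphically over the cusps, and so it is rational. Let $x\ne x'$ be points of
$X$, and let $v,v'$ be unit vectors over them. By Corollary \ref{cor:cosh} and
dominated convergence,
$$\Theta_N(v;v),\ \Theta_N(v';v')\to1,\qquad
\Theta_N(v;v'),\ \Theta_N(v';v)\to0\qquad(N\to\infty).$$
For large $N$, the function $\Theta_N(f;v)/(\Theta_N(f;v)+\Theta_N(f;v'))$ is
regular at $x$ and $x'$, and takes different values there. A subfield of $\C(X)$
containing $\C$ which separates every pair of points in this way is $\C(X)$.
\end{proof}

\appendix
\section{The parameters satisfying the integrality condition}

We count parameters up to permutations of $I$, permutations of $J$, and the
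exchange of $I$ and $J$. By Lemma \ref{lem:cluster}, (INT) implies
$m_1,m_2\le3$.

\subsection{Two variables}
Let $I=\{1,2\}$ and $J=\{3,4\}$. Then $e_{12}=p$, $e_{34}=q$, and
\begin{equation}\label{eq:sigma}
\sigma=e_{13}+e_{24}=e_{14}+e_{23}=p+q+2\kappa .
\end{equation}
Conversely, let six numbers $e_{kl}=1/n_{kl}$ $(1\le k<l\le4,\ n_{kl}\ge2)$ satisfy
$e_{13}+e_{24}=e_{14}+e_{23}>e_{12}+e_{34}$. They determine parameters in
\eqref{eq:region-F2}, namely $c_1=1+p$, $c_2=1+q$ and
$$a=1-\frac{\sigma-p-q}2,\qquad b_1=\frac{1+p+e_{13}-e_{23}}2,\qquad
b_2=\frac{1+q+e_{13}-e_{14}}2 .$$

\begin{proposition}
The parameters with $m=2$ satisfying {\rm(INT)} are those in
Table \ref{tab:list} with $1/n_{12}+1/n_{34}<\sigma$. Exactly $124$ of them are
not of quadric type.
\end{proposition}

\begin{table}[htb]
$$\begin{array}{|c|l|l|c|c|}
\hline
(n_{13},n_{14};n_{23},n_{24})&n_{12}&n_{34}&\sigma&\text{number}\\
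\hline
(2,2;2,2)&\ge2&\ge2&1&\infty\\
(3,3;3,3)&2,3,4,5,6,9&2,3,4,5,6,9&2/3&15\\
(4,4;4,4)&2,3,4,6&2,3,4,6&1/2&2\\
(2,3;2,3)&2,3,4,5,6,9&2,3,\dots,10,12,18&5/6&63\\
(2,4;2,4)&2,3,4,6&2,3,4,5,6,8,12&3/4&23\\
(2,5;2,5)&2,5&2,3,4,5,10&7/10&5\\
(2,6;2,6)&2,3&2,3,4,5,6,9&2/3&5\\
(2,8;2,8)&2,4&2,3,4,8&5/8&3\\
(3,4;3,4)&2,3,4,6&2,3,4&7/12&3\\
(2,3;3,6)&2,3,4,6&2,3,4,6&2/3&5\\
\hline
\end{array}$$
\caption{Solutions of (INT), subject to $1/n_{12}+1/n_{34}<\sigma$}
\label{tab:list}
\end{table}

\begin{proof}
All $e_{ij}$ are positive by Lemma \ref{lem:cluster}. By \eqref{eq:e0}, we have
$2e_{01}=1-q-e_{23}-e_{24}$, and three similar formulas. Let $A(n,n')$ be the set
of integers $Q\ge2$ such that $Q(1-1/n-1/n')$ is at most $1$ or belongs to
$\{1+2/k\mid k\in\N\}$. Then the conditions on the $e_{0k}$ are equivalent to
$$n_{12}\in A(n_{13},n_{23})\cap A(n_{14},n_{24}),\qquad
n_{34}\in A(n_{13},n_{14})\cap A(n_{23},n_{24}).$$
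Since $1+2/k\le3$, they imply $3p\ge1-\sigma$ and $3q\ge1-\sigma$. As
$\sigma>p+q$, we obtain $\sigma>2/5$.

Suppose that the matrix $(n_{ij})$ has two equal rows or columns. By symmetry, it
is $(n,n';n,n')$ with $n\le n'$. The set $A(2,2)$ contains all $Q\ge2$, and the
other non-empty sets $A(n,n)$ are
\begin{gather*}
A(3,3)=\{2,3,4,5,6,9\},\quad A(4,4)=\{2,3,4,6\},\quad A(5,5)=\{2,5\},\\
A(6,6)=\{2,3\},\quad A(8,8)=\{2,4\},\quad A(12,12)=\{2\}.
\end{gather*}
The pairs $(n,n')$ with $\sigma>2/5$ give the first nine rows of the table, and the
further pairs
$$(2,12),\ (3,5),\ (3,6),\ (3,8),\ (3,12),\ (4,5),\ (4,6).$$
For these, the largest permitted values of $(n_{12},n_{34})$ are
$(2,4)$, $(5,3)$, $(3,6)$, $(4,2)$, $(2,2)$, $(2,2)$, $(3,2)$, respectively, and
$p+q<\sigma$ fails.

Otherwise we may assume that $n_{13}<n_{14}\le n_{23}<n_{24}$. By \eqref{eq:sigma}
and $\sigma>2/5$, the matrix is one of
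$$(2,3;3,6),\quad(2,3;4,12),\quad(3,4;4,6),\quad(3,4;6,12),\quad(2,3;5,30).$$
The first gives the last row of the table. For the next three, the largest
permitted values of $(n_{12},n_{34})$ are $(2,3)$, $(2,2)$, $(3,4)$, and
$p+q<\sigma$ fails. The last is excluded since $A(5,30)$ is empty. In the rows with
a symmetric matrix, the pair $(n_{12},n_{34})$ is counted without order.
\end{proof}

\subsection{More variables}

\begin{proposition}
For $m\ge3$, exactly three sets of parameters satisfy {\rm(INT)}. They have
$(m_1,m_2)=(3,2)$ and
$$\mu_i=\frac14,\qquad \mu_j=\frac14+\kappa,\qquad
\kappa\in\Big\{\frac1{12},\frac18,\frac16\Big\}.$$
Their Schwarz's maps embed $3$-dimensional manifolds in $\P^5$, and their
monodromy groups are thin and discrete in $PU(3,3)$.
\end{proposition}

\begin{proof}
We may assume that $m_1=3$. The sum of the three exponents $e_{kl}$ $(k,l\in I)$ is
$1+2p$, so one of them is $\frac12$. Thus the smallest weight $\mu_i$ in $I$ is at
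most $\frac14$. By \eqref{eq:bounds} and \eqref{eq:e0},
\begin{equation}\label{eq:three}
\mu_j\ge\tfrac12+\kappa-\mu_i\ge\tfrac14+\kappa,\qquad
2q\ge\mu_I-\mu_i-\kappa\ge\tfrac12-\kappa .
\end{equation}
These inequalities exclude $m_2=3$. So $m_2=2$, and $e_{0j}\le p$ gives
$2p\ge\frac14$. Hence the three orders in $I$ are $(2,2,n)$ for some $n$, and
$\mu_i=1/(2n)$. Now \eqref{eq:three} gives
$1-1/n-\kappa\le2q\le2/n-4\kappa$, and so $n=2$. Thus all weights in $I$ are
$\frac14$, and $p=\frac14$.

For $J=\{j,j'\}$, we have $e_{0j'}=\frac12-e_{ij}$. By (INT), $n_{ij}$ is $2$ or $4$.
The value $4$ gives $q\le\frac14-2\kappa$, contrary to \eqref{eq:three}. Hence
$\mu_j=\mu_{j'}=\frac14+\kappa$, and
$$e_{jj'}=q=\tfrac12-2\kappa,\qquad e_{0i}=\kappa,\qquad e_{0j}=0 .$$
With $q=1/Q$, the remaining condition is $q/\kappa=4/(Q-2)\in\N$, that is,
$Q=3,4,6$. The last assertion follows from Theorems \ref{th:image},
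\ref{th:monod} and \ref{th:thin}.
\end{proof}

\end{document}
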